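\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\ep}{\epsilon}
\newcommand{\tL}{\tilde L}
\newcommand{\hT}{\hat T}
\newcommand{\hz}{\hat z}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title[Convergence rate for common subsequences]{A square-root convergence rate for longest common subsequences and alignment scores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
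We consider the optimal alignment score $L_n$ of two independent i.i.d.\ words of length $n$, the main example being the length of their longest common subsequence. For $\gamma=\lim_n EL_n/n$, the best known bound on the nonrandom error $\gamma n-EL_n$ has been of order $\sqrt{n\log n}$. We show that the error is at most an absolute constant times $\sqrt n$, for all letter distributions and all score functions with values in $[0,1]$. The same holds for words of unequal length, and no better rate holds in this generality. We also show that in any direction where the limit shape has finite nonzero curvature, the error is $o(\sqrt n)$ and the score, centered at its linear approximation, satisfies a central limit theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Fix a finite alphabet $\mA$, two words $X=(X_i)_{i\in\ZZ}$ and $Y=(Y_j)_{j\in\ZZ}$, and a \emph{score function} $\mathsf s:\mA^2\to[0,1]$. For $u\le v$ in $\RR^2$ (coordinatewise), an \emph{alignment} from $u$ to $v$ is a pair of integer sequences $u_1<i_1<\dots<i_k\le v_1$ and $u_2<j_1<\dots<j_k\le v_2$, with $k\ge0$. The \emph{optimal score} is
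\[
 L(u,v)=\max\Big\{\sum_{l=1}^k\mathsf s(X_{i_l},Y_{j_l}):\ \text{alignments from $u$ to $v$}\Big\}.
\]
For $\mathsf s(x,y)=1_{\{x=y\}}$ this is the length of the \emph{longest common subsequence} (LCS) of the two subwords. Our standing assumption is the following.

\medskip\noindent{\bf A1. Independent letters.} The words $X,Y$ are independent and each is i.i.d. Their letter distributions may differ.

\medskip
Write $|v|=v_1+v_2$ and $\ell(v)=EL(0,v)$ for $v\in[0,\infty)^2$. By superadditivity the \emph{limit shape} $\gamma(v)=\lim_t\ell(tv)/t$ exists. It is concave and homogeneous, and it is nondecreasing and $1$-Lipschitz in each coordinate. For the LCS of uniform words, $\gamma(1,1)$ is the constant of Chv\'atal and Sankoff \cite{CS75}. The discrepancy $L(0,v)-\gamma(v)$ has a random part $L(0,v)-\ell(v)$ and a nonrandom part, whose size is
\[
 D(v)=\gamma(v)-\ell(v)\ge0.
\]

The random part has variance $O(|v|)$ \cite{St86} and Gaussian tails on scale $|v|^{1/2}$. This order is attained, for example by the LCS of strongly biased binary words \cite{LM09}. For the nonrandom part of the LCS, Alexander \cite{Al94} proved in 1994 that
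\begin{equation}\label{old}
 D(n,n)\le C\sqrt{n\log n}.
\end{equation}
Other proofs and extensions appear in \cite{Rh95}, \cite{Al97} and, for general score functions, \cite{LMT12}. To our knowledge the order in \eqref{old} has not been improved. It leaves open whether $(L(0,(n,n))-\gamma(n,n))/\sqrt n$ is even tight. On the basis of simulations, Bukh and Cox \cite{BC22} conjecture that the order is $n^{1/3}$ for uniform binary words. They also prove that order $\sqrt n$ occurs when one of the words is periodic.

The logarithm in \eqref{old} is the entropy of the point at which an optimal alignment is cut. The same logarithm arises in first passage percolation (FPP). There Alexander \cite{Al20} removed it for isotropic models, under a concentration hypothesis, by a multiscale argument that bounds fluctuations uniformly over endpoints. Sharper and unconditional results for rotationally invariant FPP are in \cite{BSS23}, \cite{BSS26} and \cite{AB26}. All of these use that the limit shape is a Euclidean ball. For alignments the limit shape is unknown and may have corners. Our first main result needs no information about it.

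\begin{theorem}\label{rate}
There is an absolute constant $C_1$ such that, under A1,
\[
 0\le\gamma(v)-EL(0,v)\le C_1|v|^{1/2}\quad\text{for all }v\in[0,\infty)^2.
\]
Consequently $P\big(|L(0,v)-\gamma(v)|>(C_1+t)|v|^{1/2}\big)\le2e^{-2t^2}$ for all $t>0$.
\end{theorem}

\begin{remark}\label{sharp}
The rate is optimal under A1. For uniform words on $\{0,1\}$ and $\mathsf s(x,y)=xy$, the score $L(0,(n,n))$ is the minimum of two independent binomial variables, so $D(n,n)\sim\frac12\sqrt{n/\pi}$. The same is true for the LCS when $X$ is uniform on $\{0,1\}$ and $Y$ is uniform on $\{1,2\}$.
\end{remark}

In these examples the limit shape has a corner and the limit law is not normal. Our second result concerns a ratio $\rho>0$ of word lengths at which the shape is curved.

\medskip\noindent{\bf A2. Curvature at $\rho$.} There are a linear function $f$ on $\RR^2$ and constants $c,C>0$ such that
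\[
 cs^2\le f(1,\rho+s)-\gamma(1,\rho+s)\le Cs^2\quad\text{for all sufficiently small }|s|.
\]

\begin{theorem}\label{clt}
Suppose A1 and A2 hold, and let $v_n=(n,\rho n)$. Then $D(v_n)=o(\sqrt n)$, the limit $\sigma^2=\lim_n\var(L(0,v_n))/n\in[0,\infty)$ exists, and
\[
 \frac{L(0,v_n)-n\gamma(1,\rho)}{\sqrt n}\ \Longrightarrow\ N(0,\sigma^2).
\]
\end{theorem}

Thus under A2 the nonrandom part is of smaller order than the random part whenever the variance is linear. Houdr\'e and I\c{s}lak \cite{HI23} give a central limit theorem for the LCS centered at its mean, assuming a linear lower bound on the variance. That does not bear on $D$, and we do not use it.

Theorem \ref{rate} is unconditional, but Theorem \ref{clt} is not. The concave function $\gamma(1,\cdot)$ is twice differentiable at almost every $\rho$, and A2 holds at each such point where the second derivative is nonzero. We do not verify A2 at any particular $\rho$, and we do not reach the conjectured order $n^{1/3}$.

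\begin{remark}\label{strategy}
The proofs proceed in the following order.
\begin{itemize}
\item[(1)] Bound scores from below, uniformly over an interval of endpoints, in terms of the unknown $D$ on smaller scales.
\item[(2)] Use (1) to round the midpoint of an optimal alignment to a net of effectively bounded size. Comparing the scales $|v|$ and $2|v|$ then gives Theorem \ref{rate}.
\item[(3)] Under A2, deduce that the rescaled scores are tight as functions of the endpoints.
\item[(4)] Find a \emph{flat scale}, on which the random part of the score hardly depends on the endpoints.
\item[(5)] Use one flat scale to show that on all large scales the score is nearly a sum of local functions of $X$ and local functions of $Y$.
\end{itemize}
\end{remark}

\begin{remark}\label{credit}
Steps (1) and (2) follow the idea of \cite{Al20}. A path is approximated on grids that become finer near its endpoints, the entropy of each grid is paid for on that grid's own scale, and a comparison of two scales bounds the nonrandom error. Passing from lower to upper bounds by prolonging a path to fixed endpoints is a device from \cite{BSS14}. As observed in \cite{Al20}, that device presupposes the bound on the nonrandom error. We avoid the circularity by making the prolongations short, so that they carry only a small multiple of the unknown error. In place of the known curvature of \cite{Al20}, we let the second differences of $\gamma$ determine the grids.

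Step (4) sets a Gaussian fluctuation against a boundary term, in the spirit of Aizenman and Wehr \cite{AW90}. Step (5) uses the endpoint averaging of Benjamini, Kalai and Schramm \cite{BKS03} and the comparison of two correlated environments from \cite{Ch14}.
\end{remark}

The letters $c,C$ denote positive constants whose values may change from line to line. They are absolute in Section \ref{secrate}. After that they may depend on the model and on $\rho$. We write $\|\cdot\|$ for the $L^2$ norm.

\section{Proof of Theorem \ref{rate}}\label{secrate}

We begin with three standard facts. Let $e=(0,1)$. First, for $u_1\le t\le v_1$,
\begin{equation}\label{cut}
 L(u,v)=\max_{u_2\le z\le v_2}\big[L(u,(t,z))+L((t,z),v)\big].
\end{equation}
Moving an endpoint by $\ell^1$ distance $d$ changes $L$ by at most $d+2$, and $|EL(u,v)-\ell(v-u)|\le2$.

Second, suppose $F$ depends on $N$ letters and changes by at most $d$ when one letter is changed. The bounded differences inequality \cite{Mc89} says that
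\begin{equation}\label{bd}
 Ee^{\lambda(F-EF)}\le e^{\lambda^2d^2N/8},\quad\lambda\in\RR.
\end{equation}
This applies with $d=1$ to $L(u,v)$, and to a supremum over endpoints of $\pm L$ plus a nonrandom function. In particular the second statement of Theorem \ref{rate} follows from the first.

Third, alignments correspond to monotone paths in the planar grid with one diagonal added to each square. Exchanging two paths at a vertex where they meet gives the Monge inequality: for fixed $r<t$ and $L[a,b]=L((r,a),(t,b))$,
\begin{equation}\label{monge}
 L[a,b]+L[a',b']\ge L[a,b']+L[a',b]\quad\text{whenever }a\le a'\le b\le b'.
\end{equation}
Taking expectations with $a'=a+1$ and $b'=b+1$ shows that $\ell(v_1,\cdot)$ is concave on the nonnegative integers. Hence
\begin{equation}\label{concave}
 \ell(v+ze)+\ell(v-ze)\le2\ell(v)+2\quad\text{for }|z|\le v_2.
\end{equation}

Define
\[
 A(r)=\max\Big(1,\ \sup_{0<|v|\le r}D(v)/|v|^{1/2}\Big).
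\]
We must show that $A$ is bounded. We need a weak form of \eqref{old} to begin with.

\begin{lemma}\label{prior}
Suppose A1 holds. Then $A(r)\le C\sqrt{\log(2+r)}$.
\end{lemma}

\begin{proof}
For $|v|\le1$ use $D(v)\le\gamma(v)\le|v|$. For $|v|\ge1$ apply \eqref{cut} to $L(0,2v)$ with $t=v_1$. The maximum has at most $2v_2+1$ distinct terms, each of mean at most $2\ell(v)+4$ by \eqref{concave}. So \eqref{bd} gives
\[
 D(v)\le\tfrac12D(2v)+C\sqrt{|v|\log(2+|v|)}.
\]
Iterate, and use $2^{-k}D(2^kv)\to0$.
\end{proof}

Given a linear function $f$, we write $\tL(u,v)=L(u,v)-f(v-u)$. This is superadditive, as $L$ is. The next lemma is the chaining estimate. It has no logarithm, although the number of endpoints may be of order $|v|$.

\begin{lemma}\label{chain}
Suppose A1 holds. Let $|v|\ge1$, $0<w\le v_2$ and $\Lambda\ge0$. Let $f$ have coefficients in $[0,1]$ and satisfy $(f-\gamma)(v+ze)\le\Lambda$ for all $|z|\le w$. Then for every $u\in\RR^2$,
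\[
 E\sup_{|z|\le w/4}\big[-\tL(u,u+v+ze)\big]\le\Lambda+CA(|v|)\,|v|^{1/2}.
\]
The same bound holds with $\tL(u-ze,u+v)$ in place of $\tL(u,u+v+ze)$.
\end{lemma}

\begin{proof}
For $|z|\le w/4$ let $z_j$ be a nearest multiple of $2^{-j-1}w$, with $z_0=0$. Put $u^j=u+(1-2^{-j})v+z_je$. Since $|z_{j+1}-z_j|\le2^{-j-1}w$, the $j$th \emph{link} $u^{j+1}-u^j$ has the form $2^{-j-1}(v+z'e)$ with $|z'|\le w$. Its coordinates are nonnegative and their sum is at most $2^{-j}|v|$. By homogeneity,
\[
 E\big[-\tL(u^j,u^{j+1})\big]\le2^{-j-1}\Lambda+A(|v|)(2^{-j}|v|)^{1/2}+2.
\]
Let $J$ be the least integer with $2^{-J}|v|\le1$. As $z$ varies there are at most $C2^j$ possible pairs $(u^j,u^{j+1})$. By \eqref{bd}, for $j<J$ the expected maximum of $-\tL(u^j,u^{j+1})$ over these pairs is therefore at most
\[
 2^{-j-1}\Lambda+CA(|v|)\big((j+1)2^{-j}|v|\big)^{1/2}.
\]
The last link satisfies $-\tL(u^J,u+v+ze)\le2$. Sum over $j$ and use superadditivity. The final statement follows by reversing both words.
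\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Fix $\ep\in(0,1)$, to be specified. Let $v$ have positive coordinates and $r=|v|\ge1/\ep$, and put $v'=(1+\ep)v$. We bound $D(v')$ in terms of $D(2v)$.

The second difference
\[
 \Pi(z)=2\gamma(v)-\gamma(v+ze)-\gamma(v-ze),\quad|z|\le v_2,
\]
is even and convex, with $\Pi(0)=0$. Let $w>0$ be the largest $z\le v_2$ with $\Pi(z)\le\sqrt r$. Then
\begin{equation}\label{pen}
 \Pi(z)\ge\sqrt r\,\big(|z|/w-1\big)\quad\text{for all }|z|\le v_2.
\end{equation}
Choose a linear $f\ge\gamma$ with $f(v)=\gamma(v)$. Its coefficients lie in $[0,1]$. The nonnegative numbers $(f-\gamma)(v\pm ze)$ have sum $\Pi(z)$, so each is at most $\sqrt r$ when $|z|\le w$.

For $\hz\in(\ep w/4)\ZZ\cap[-v_2,v_2]$ let $u^\pm=(1\pm\ep)v+\hz e$, and define
\[
 R^+_{\hz}=\sup_{|z-\hz|\le\ep w/4}\big[-\tL(v+ze,u^+)\big],\qquad
 R^-_{\hz}=\sup_{|z-\hz|\le\ep w/4}\big[-\tL(u^-,v+ze)\big],
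\]
\[
 V_{\hz}=\tL(0,u^+)+\tL(u^-,2v)+R^+_{\hz}+R^-_{\hz}.
\]
If $|z|\le v_2$ and $|z-\hz|\le\ep w/4$, superadditivity gives
\[
 \tL(0,v+ze)\le\tL(0,u^+)+R^+_{\hz},\qquad\tL(v+ze,2v)\le\tL(u^-,2v)+R^-_{\hz}.
\]
So by \eqref{cut},
\begin{equation}\label{net}
 \tL(0,2v)\le\max_{\hz}V_{\hz}.
\end{equation}

Lemma \ref{chain}, applied to $\ep v$ with width $\ep w$ and $\Lambda=\ep\sqrt r$, gives $ER^\pm_{\hz}\le CA(r)\sqrt{\ep r}$. The first two terms of $V_{\hz}$ have displacements $v'\pm\hz e$. By \eqref{concave} their total mean is at most $4-2D(v')$. Since $\ell\le\gamma$, it is also at most $2-(1+\ep)\Pi(\hz/(1+\ep))$. With $d=2D(v')/\sqrt r$ and \eqref{pen}, we obtain
\[
 EV_{\hz}/\sqrt r\le C+CA(r)\sqrt\ep-\max\big(d,|\hz|/w\big).
\]
Each $V_{\hz}$ depends on at most $Cr$ letters, and one letter changes it by at most $4$. Hence \eqref{net}, Jensen's inequality and \eqref{bd} give
\begin{align*}
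 -\frac{D(2v)}{\sqrt r}\le\log\sum_{\hz}Ee^{V_{\hz}/\sqrt r}
 &\le C+CA(r)\sqrt\ep+\log\sum_{k\in\ZZ}e^{-\max(d,\ep|k|/4)}\\
 &\le CA(r)\sqrt\ep-d+\log\frac{C(1+d)}{\ep}.
\end{align*}
Since $\log(1+d)\le d/10+2$ and $d\ge2D(v')/|v'|^{1/2}$, it follows that
\[
 \frac95\,\frac{D(v')}{|v'|^{1/2}}\le\big(\sqrt2+C\sqrt\ep\big)A(2r)+\log\frac C\ep.
\]
Now fix $\ep$ so that $\sqrt2+C\sqrt\ep\le3/2$. The vectors $v'$ not covered above either have $|v'|\le2/\ep$ or have $D(v')=0$. Thus for all $r>0$,
\[
 A(r)\le\tfrac56A(2r)+C.
\]
Iterating gives $A(r)\le(5/6)^kA(2^kr)+6C$. By Lemma \ref{prior} the first term tends to $0$ as $k\to\infty$.
\end{proof}

\section{Regularity of scores and straightness of alignments}

From now on A1 and A2 hold, and $f(v)=\alpha v_1+pv_2$ is the function in A2. By concavity $f\ge\gamma$, with equality only on the ray through $(1,\rho)$. Since $\gamma$ is nondecreasing and $\gamma(1,0)=0$, both $\alpha$ and $p$ are positive.

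We measure positions in $Y$ by their \emph{offset} from this ray. For $r<t$ let
\[
 T_{r,t}(a,b)=\tL\big((r,\rho r+a),(t,\rho t+b)\big),
\]
with value $-\infty$ if the endpoints are not ordered. We call $(r,t]$ a \emph{slab}. By \eqref{cut}, $T_{r,t}(a,b)=\max_z[T_{r,s}(a,z)+T_{s,t}(z,b)]$ for $r<s<t$.

The convex function $\Pi_m(s)=(f-\gamma)(m,\rho m+s)$, defined for $s\ge-\rho m$, satisfies
\begin{equation}\label{curv}
 c\,\varphi_m(s)\le\Pi_m(s)\le Cs^2/m,\quad\text{where }\varphi_m(s)=\min(s^2/m,|s|).
\end{equation}
By Theorem \ref{rate}, for $m\ge1$,
\begin{equation}\label{mean}
 \big|ET_{r,r+m}(a,a+s)+\Pi_m(s)\big|\le C\sqrt{m+|s|}.
\end{equation}
The offset scale that matches fluctuations of size $\sqrt m$ is $\Delta_m=m^{3/4}$, so we put
\[
 \hT_m(x,y)=m^{-1/2}T_{0,m}(x\Delta_m,y\Delta_m).
\]
Throughout, $m$ exceeds a suitable constant.

\begin{lemma}\label{upper}
For all $r,a,m$ there is a variable $W\ge0$, with $Ee^{\lambda W}\le e^{C(1+\lambda^2)}$ for $\lambda\ge0$, such that
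\[
 T_{r,r+m}(a',b)\le\sqrt m\,W-c\,\varphi_m(b-a')\quad\text{for all }|a'-a|\le\Delta_m\text{ and all }b.
\]
It depends only on the letters of $X$ in the slab and the letters of $Y$ within distance $Cm$ of $\rho r+a$. The analogous statement holds with the two ends exchanged.
\end{lemma}

\begin{proof}
We take $r=a=0$ for notation. If $b-a'\ge2m/p$ then $T_{0,m}(a',b)\le-p(b-a')/2$, and there is nothing to prove. Cover the remaining pairs by boxes $|a'|\le\Delta_m$, $|b-k\Delta_m|\le\Delta_m$, with $k\in\ZZ$ and $|k|\Delta_m\le Cm$. In such a box,
\[
 T_{0,m}(a',b)\le T_{-m,2m}(0,k\Delta_m)-T_{-m,0}(0,a')-T_{m,2m}(b,k\Delta_m).
\]
Bound the last two terms by Lemma \ref{chain}, with $w=4\Delta_m$ and $\Lambda=C\sqrt m$, and the first by \eqref{curv} and \eqref{mean}. For small $c$, the supremum of $T_{0,m}(a',b)+c\varphi_m(b-a')$ over the box then has mean at most $\sqrt m(C-c|k|)$.

Let $\sqrt m\,W$ be the positive part of the maximum over all the boxes. Applying \eqref{bd} to each box and summing exponential moments gives $EW\le C$. Applying \eqref{bd} to $W$ completes the proof. For the last statement, reverse both words.
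\end{proof}

\begin{lemma}\label{tight}
For all $M,\ep>0$ there is $\delta>0$ such that for all large $m$, with probability at least $1-\ep$,
\[
 |\hT_m(x,y)-\hT_m(x',y')|\le\ep
\]
for all $x,x',y,y'\in[-M,M]$ with $|x-x'|,|y-y'|\le\delta$.
\end{lemma}

\begin{proof}
By reversal it is enough to treat increments in $y$. By \eqref{monge} these are monotone in $x$, so it is enough to treat $x=\pm M$. Fix such an $x$, and fix $y,y'\in[-M,M]$ with $\delta=|y-y'|\in[m^{-1/2},\delta_0]$, where $\delta_0=\delta_0(M)$ is small. We claim that
\begin{equation}\label{holder}
 P\big(\hT_m(x,y')-\hT_m(x,y)\le-\delta^{1/8}\big)\le C\exp(-c\delta^{-1/4}).
\end{equation}

Let $a,b,b'$ be $x,y,y'$ multiplied by $\Delta_m$. Put $m'=\delta^{1/2}m$ and $R=\delta^{1/8}\Delta_m$, so that $R/m'\le m^{-1/16}$. Let $z$ be the offset at row $m-m'$ of an optimal alignment for $T_{0,m}(a,b)$. Lemma \ref{upper}, applied to both pieces, gives
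\[
 T_{0,m}(a,b)\le\sqrt m\,(W+W')-c\,\varphi_{m'}(z-b).
\]
Since $\varphi_{m'}(R)=\delta^{-1/4}\sqrt m$, it follows from \eqref{bd} and \eqref{mean} that $P(|z-b|>R)\le C\exp(-c\delta^{-1/2})$.

Superadditivity gives
\[
 T_{0,m}(a,b')-T_{0,m}(a,b)\ge T_{m-m',m}(z,b')-T_{m-m',m}(z,b).
\]
By \eqref{monge}, when $|z-b|\le R$ the right side is at least the smaller of its values at the two nonrandom points $z=b\pm R$. By \eqref{curv} and convexity, $\Pi_{m'}$ has slope at most $CR/m'$ in absolute value on $[-2R,2R]$. So each of these two values has mean at least
\[
 -C\sqrt{m'}-C\delta\Delta_mR/m'\ge-C\delta^{1/4}\sqrt m,
\]
and has Gaussian tails on scale $\sqrt{m'}=\delta^{1/4}\sqrt m$. This proves \eqref{holder}.

Now sum \eqref{holder} over ordered pairs of neighboring dyadic points, for all small dyadic $\delta\ge m^{-1/2}$. Increments over distance at most $2m^{-1/2}$ are at most $Cm^{-1/4}$ surely. The lemma follows by chaining.
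\end{proof}

By \eqref{bd} and \eqref{mean}, $\hT_m(x,y)$ is bounded in every $L^q$, locally uniformly in $x,y$. So the means $E\hT_m$ are also asymptotically equicontinuous.

The next lemma says that, seen on a coarse enough grid, an optimal alignment carries little information. We write $H$ for Shannon entropy.

\begin{lemma}\label{select}
Let $k\ge1$, and let $z_0,z_k$ be nonrandom with $|z_k-z_0|\le k\Delta_m$. Let $z_1,\dots,z_{k-1}$ be a measurably chosen maximizer of $\sum_iT_{(i-1)m,im}(z_{i-1},z_i)$. For each $R\ge1$ the $z_i$ can be rounded to a nonrandom translate of $R\Delta_m\ZZ$, giving $\hz=(\hz_0,\dots,\hz_k)$ with $|\hz_i-z_i|\le R\Delta_m$, so that
\[
 E\#\{i:\hz_i\ne\hz_{i-1}\}\le Ck/R,\qquad H(\hz)\le k\,\eta(R)^2.
\]
Here $\eta(R)\ge1/R$ does not depend on $m$ or $k$, and $\eta(R)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $n_i=\lfloor z_i/\Delta_m\rfloor$. Call step $i$ \emph{slow} if $\rho m+(n_i-n_{i-1})\Delta_m\le\alpha m/4$. A slow step uses at most $\alpha m/3$ letters of $Y$, so its term in the sum is at most $-\alpha m/2$. Together with Lemma \ref{upper}, this gives
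\[
 m^{-1/2}T_{0,km}(z_0,z_k)\le Ck+\sum_{i\text{ not slow}}W_i(n_{i-1})-c\sum_i|n_i-n_{i-1}|,
\]
where $W_i(n)$ is the variable of that lemma for slab $i$ and offset $n\Delta_m$.

Fix a possible sequence $(n_i)$. Each step that is not slow advances at least $\alpha m/5$ along $Y$, and no step moves backward. So the variables in the first sum split into boundedly many independent families, and H\"older's inequality gives $E\exp\sum W_i(n_{i-1})\le e^{Ck}$. Summing over sequences yields
\[
 E\max_{(n_i)}\Big[\sum_{i\text{ not slow}}W_i(n_{i-1})-\frac c2\sum_i|n_i-n_{i-1}|\Big]\le Ck.
\]
Since $ET_{0,km}(z_0,z_k)\ge-Ck\sqrt m$ by \eqref{curv} and \eqref{mean}, we conclude that $E\sum_i|z_i-z_{i-1}|\le Ck\Delta_m$.

Round the $z_i$ down to a uniformly random translate of the grid. On average over the translate, $|\hz_i-\hz_{i-1}|$ equals $|z_i-z_{i-1}|$. So for some nonrandom translate, the integers $(\hz_i-\hz_{i-1})/(R\Delta_m)$ have total expected absolute value at most $Ck/R$. The largest entropy of an integer variable with absolute mean at most $x$ is concave in $x$ and tends to $0$ with $x$. Both assertions follow.
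\end{proof}

We call step $i$ \emph{regular} if $\hz_i=\hz_{i-1}$. The lemma is used as follows. Suppose that for each possible value $\mathbf z$ of $\hz$ we have a variable $\Phi(\mathbf z)$ with $Ee^{\lambda\Phi(\mathbf z)}\le e^{B^2k\lambda^2}$ for all $\lambda>0$. Let $\mathbf p$ be the law of $\hz$. Jensen's inequality, applied to $\lambda\Phi(\hz)+\log\mathbf p(\hz)$, gives $\lambda E\Phi(\hz)\le H(\hz)+B^2k\lambda^2$. Hence
\begin{equation}\label{ent}
 E\Phi(\hz)\le2Bk\,\eta(R).
\end{equation}

Call a variable \emph{local} at $(i,z)$ if it depends only on the letters of $X$ in slab $i$ and the letters of $Y$ with index within $2R\Delta_m$ of $[\rho(i-1)m+z,\rho im+z]$. If $R\Delta_m\le\rho m/10$, each regular step advances at least $\rho m/2$ along $Y$. For a fixed value of $\hz$, a variable local at one regular step then shares letters with those of only boundedly many others. By H\"older's inequality as above, a sum over regular steps of centered local variables bounded by $B$ satisfies \eqref{ent}, with $CB$ in place of $B$. In particular, if $\mE_i(z)$ are local events of probability at most $\pi$, then
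\begin{equation}\label{rare}
 E\#\{i:\ i\text{ is not regular, or }\mE_i(\hz_i)\text{ occurs}\}\le k\big(\pi+C\eta(R)\big).
\end{equation}

\section{Existence of a flat scale}

This section carries out (4) of Remark \ref{strategy}.

\begin{proposition}\label{flat}
For all $R,\delta>0$ there are arbitrarily large integers $m$ such that, with $\xi=\hT_m(0,0)-E\hT_m(0,0)$,
\[
 P\Big(\sup_{|x|,|y|\le R}\big|\hT_m(x,y)-E\hT_m(x,y)-\xi\big|>\delta\Big)\le\delta.
\]
\end{proposition}

The idea is as follows. The total influence of slabs on the score increases as the slabs are refined, and it is bounded. So within a very short slab, the effects of the subslabs must be nearly additive. Additivity is impossible if a subslab has a chance of offering a better score than its own effect accounts for, since many such chances could be strung together. This identifies the effect of a subslab, independently of the endpoints.

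We often use the elementary inequalities
\begin{equation}\label{interp}
 E|\zeta|=2E\zeta_+-E\zeta,\qquad E\zeta^2\le(E|\zeta|)^{2/3}(E\zeta^4)^{1/3}.
\end{equation}

\subsection{Step 1. Scaling limits.}
By Lemma \ref{tight}, along a subsequence of $n=2^j$ the functions
\[
 n^{-1/2}T_{rn,tn}(x\Delta_n,y\Delta_n),\quad0\le r<t\text{ dyadic rationals},
\]
converge jointly in law, locally uniformly in $(x,y)$, to continuous random functions $\mL_{r,t}(x,y)$. We call any such family a \emph{limit}, and write $\mL_J$ for $\mL_{r,t}$ when $J=(r,t]$. If $h$ is a power of $2$, then $h^{-1/2}\mL_{hr,ht}(x\Delta_h,y\Delta_h)$ is again a limit. All limits have the following properties, with common constants.

\begin{itemize}
\item[(L1)] For $r<s<t$ we have $\mL_{r,t}(x,y)=\max_z[\mL_{r,s}(x,z)+\mL_{s,t}(z,y)]$. Indeed, Lemma \ref{upper} makes the maximizers tight before the limit is taken.
\item[(L2)] Let $\mF_J$ be generated by the $\mL_{J'}$ with $J'\subset J$. These $\sigma$-fields are independent for disjoint slabs. The law is invariant under dyadic time shifts and under the spatial shifts $U_s\mL(x,y)=\mL(x+s,y+s)$. To see the independence, note that a given score in a slab uses $O(\Delta_n)$ letters of $Y$ outside $(\rho rn,\rho tn]$. Replacing them by copies private to that slab changes the score by $O(\Delta_n^{1/2})=o(\sqrt n)$ in $L^2$.
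\item[(L3)] Lemmas \ref{upper} and \ref{tight} hold on every scale $h$, with $s^2/h$ in place of $\varphi_m(s)$. Also $E\mL_{0,h}(x,y)\ge-C(\sqrt h+(y-x)^2/h)$.
\item[(L4)] A \emph{maximum functional} of $J$ is an a.s.\ finite variable $G=\sup[\mL_J(x,y)+\phi(x,y)]$, where $\phi$ and the range of the supremum are nonrandom. Any such $G$ satisfies $Ee^{\lambda(G-EG)}\le e^{C|J|\lambda^2}$. This comes from \eqref{bd} when the range is finite, and from monotone approximation in general.
\end{itemize}

Lemma \ref{select}, \eqref{ent} and \eqref{rare} hold for limits, with the same proofs. There are no slow steps, and every $\mF_J$-measurable variable counts as local.

\subsection{Step 2. Box-to-box scores.}
For a slab $J$ of length $h$, let
\[
 S^M_J(a)=\max\{\mL_J(x,y):|x-a|,|y-a|\le M\Delta_h\},\qquad\bar S^M_J(a)=S^M_J(a)-ES^M_J(a).
\]

\begin{lemma}\label{box}
For every $\ep>0$ there is $M$ such that $ES^M_J(a)\ge-\ep|J|^{1/2}$ for all limits, all slabs $J$ whose length is a power of $2$, and all $a$.
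\end{lemma}

\begin{proof}
By scaling we may take $|J|=1$. Apply Lemma \ref{select} to $\mL_{0,k}(0,0)$ with $R=M$. A regular step scores at most $S^M_{(i-1,i]}(\hz_i)$. Any other step scores at most
\[
 \sup\{\mL_{i-1,i}(x,y):|x-\hz_{i-1}|\le M,\ y\in\RR\},
\]
which for fixed $\hz_{i-1}$ has mean at most $C\log(2M)$ by (L3). Both bounds are maximum functionals. So (L2), (L4) and \eqref{ent} give
\[
 -C\sqrt k\le E\#\{\text{regular steps}\}\cdot ES^M_J(0)+\frac{Ck\log(2M)}M+Ck\,\eta(M).
\]
For large $M$ the expected number of regular steps is at least $k/2$. Let $k\to\infty$.
\end{proof}

\subsection{Step 3. Nearly additive functionals.}
Let $G$ be a maximum functional of $(0,1]$, and divide $(0,1]$ into $K$ equal slabs $J$. Put $\xi_J=E[G\mid\mF_J]-EG$.

\begin{lemma}\label{additive}
For every $\ep>0$ there are $M$ and $\theta>0$ with the following property. For all $B\ge1$ and $s_0\in(0,1]$ there are a power of two $K$ and $\delta>0$ such that, for every limit, the conditions
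\begin{itemize}
\item[(i)] $G\ge EG-B+\mL_{0,1}(a,b)$ a.s., for some nonrandom $a,b$ with $|a-b|\le B$,
\item[(ii)] $\frac1{2s_0}\int_{-s_0}^{s_0}\|G-U_sG\|^2\,ds\le\theta$,
\item[(iii)] $\|G-EG-\sum_J\xi_J\|^2\le\delta$
\end{itemize}
imply $\sum_J\|\xi_J-\bar S^M_J(a)\|^2\le\ep$.
\end{lemma}

\begin{proof}
Translate so that $a=0$. Let $\ep_1$ be small, and take $M$ from Lemma \ref{box} for $\ep_1$. Put $h=1/K$, and write $S_J=S_J^M(0)$ and $\zeta_J=(\bar S_J-\xi_J)/\sqrt h$. Given the other slabs, $G$ is a maximum functional of $J$. So by (L4), $\zeta_J$ is centered and $E\zeta_J^4\le C$.

By (L3) there is a finite set $\mN\subset[-M,M]^2$, not depending on $K$, such that with probability at least $1-\ep_1$ the maximum of $\mL_J$ over $\Delta_h\mN$ is at least $S_J-\ep_1\sqrt h$. Let $\pi=\ep_1/|\mN|$. Let $u_J$ be the largest number for which some $(x_J,y_J)\in\Delta_h\mN$ satisfies
\begin{equation}\label{quant}
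 P\big(\mL_J(x_J,y_J)-\xi_J\ge u_J\sqrt h\big)\ge\pi.
\end{equation}
A union bound over $\mN$ and Lemma \ref{box} show that $\zeta_J\le u_J+2\ep_1$ with probability at least $1-2\ep_1$. Since $\zeta_J$ is centered, this forces $u_J\ge-C\sqrt{\ep_1}$, and
\begin{equation}\label{zeta}
 E|\zeta_J|\le2u_J+C\sqrt{\ep_1}.
\end{equation}
It remains to bound the $u_J$ on average.

The map $G\mapsto\sum_J\xi_J$ is an orthogonal projection that commutes with $U_s$. Also
\[
 \|U_s\xi_J-\xi_J\|\le\|U_{s'}\xi_J-\xi_J\|+\|U_{s'-s}\xi_J-\xi_J\|.
\]
Squaring, averaging over $|s'|\le s_0/2$ and using (ii), we get
\[
 \sum_J\sup_{|s|\le s_0/2}\|U_s\xi_J-\xi_J\|^2\le8\theta.
\]
Call $J$ \emph{good} if $P(|U_s\xi_J-\xi_J|>\ep_1\sqrt h)\le\pi/2$ for all $|s|\le s_0/2$, and \emph{bad} otherwise. With $\theta=\pi\ep_1^3/16$, Chebyshev's inequality shows that at most $\ep_1K$ slabs are bad.

Take $K$ to be a large power of $32$, and $K'=K^{3/5}$. The point of this choice is that
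\begin{equation}\label{window}
 K'\Delta_h=K^{-3/20}\to0,\qquad K'\sqrt h=K^{1/10}\to\infty.
\end{equation}
Group the slabs into \emph{runs} of $K'$ consecutive slabs. Discard the runs that end after time $1-\ep_1$, and fix a remaining run $(r,r']$.

Define a nonrandom path through the run, starting at offset $0$ at time $r$. In a good slab it makes the displacement $y_J-x_J$, and in a bad slab it makes no displacement. Write $(z_J,z_J')$ for its step in $J$, and $z^*$ for its final offset. For large $K$, \eqref{window} gives $|z_J-x_J|\le s_0/2$ and $|z^*|\le1$. By \eqref{quant} and shift invariance, for good $J$ the event
\[
 \mL_J(z_J,z_J')-\xi_J\ge(u_J-\ep_1)\sqrt h
\]
has probability at least $\pi/2$. For bad $J$, the event $\mL_J(z_J,z_J)-\xi_J\ge-C\sqrt h$ has probability at least $1/2$. Outside the run, (L3) and (L4) give probability at least $1/2$ to the event
\[
 \mL_{0,r}(0,0)+\mL_{r',1}(z^*,b)-\sum_{J\not\subset(r,r']}\xi_J\ge-CB^2/\ep_1,
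\]
where the first term is omitted if $r=0$.

These events are independent. On their intersection, (i) and (L1) give
\[
 G-EG-\sum_J\xi_J\ge-\frac{CB^2}{\ep_1}+\sqrt h\Big[\sum_{J\text{ good}}(u_J-\ep_1)-C\#\{J\text{ bad}\}\Big],
\]
where the bracket involves only the slabs of the run. Choose $\delta<\frac12(\pi/2)^{K'}$. Then (iii) and Chebyshev's inequality show that the right side is at most $1$.

Summing over the remaining runs, we find that the $u_J$ of their good slabs have sum at most
\[
 K\big(C\ep_1+CB^2\ep_1^{-1}K^{-1/10}\big),
\]
which is at most $C\ep_1K$ for large $K$. At most $3\ep_1K$ slabs are bad or discarded. Hence by \eqref{zeta} the average of $E|\zeta_J|$ over all $J$ is at most $C\sqrt{\ep_1}$. By \eqref{interp} the average of $E\zeta_J^2$ is at most $C\ep_1^{1/3}$, which proves the lemma.
\end{proof}

\subsection{Step 4. The influence of a short slab.}
Let $Z=\mL_{0,1}(x,y)$. For a dyadic slab $I\subset(0,1]$, let $\nabla_IZ$ be $Z$ minus its conditional expectation given everything outside $I$. By (L1), given everything outside $I$ we have
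\[
 Z=G_I:=\max_{a,b}\big[\psi(a)+\mL_I(a,b)+\phi(b)\big],
\]
where $\psi,\phi$ are the scores before and after $I$. Hence by (L4),
\[
 q(h):=\sum_{|I|=h}\|\nabla_IZ\|^2\le C.
\]

Let $h\le N$ be negative powers of $2$. For $J\subset I$ with $|J|=h$ and $|I|=N$, define $\xi_J$ from $G_I$ as in Step 3, conditionally on the outside of $I$. Consider the Hoeffding decomposition of $G_I$ over the slabs $J$. A component involving $j\ge1$ slabs is counted $j$ times in $q(h)$ and once in $q(N)$, while the $\xi_J$ are the components with $j=1$. Therefore
\begin{equation}\label{hoef}
 \sum_I\Big\|\nabla_IZ-\sum_{J\subset I}\xi_J\Big\|^2\le q(h)-q(N),\qquad
 \sum_J\|\nabla_JZ-\xi_J\|^2\le2\big(q(h)-q(N)\big).
\end{equation}
In particular $q(h)$ increases to a finite limit $q(0+)$ as $h\downarrow0$.

\begin{lemma}\label{influence}
Let $\ep>0$, and let $M$ be as in Lemma \ref{additive}. For every $M_1$ there is $B_1$ such that the following holds for every limit, all $|x|,|y|\le M_1$, and all sufficiently small $h=2^{-j}$. There are random points $a_J\in[-B_1,B_1]$, each determined by the slabs other than $J$, with
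\[
 \sum_{|J|=h}\big\|\nabla_JZ-\bar S^M_J(a_J)\big\|^2\le C\ep.
\]
\end{lemma}

\begin{proof}
Let $N$ be small, and choose $I$ uniformly among the dyadic slabs of length $N$. We rescale $I$ to unit length and check the conditions of Lemma \ref{additive} for $G=G_I$, given $I,\psi,\phi$. Let $a,b$ be the offsets at which a maximizing path for $Z$ enters and leaves $I$.

\emph{Condition (i).} Use \eqref{rare}, (L3) and (L4), taking $R$ large and then $B$ large. With probability at least $1-\ep$,
\[
 |a-b|\le B,\qquad\mL_I(a,b)\le B/2,\qquad G\ge E[G\mid I,\psi,\phi]-B/2.
\]
Lemma \ref{upper}, applied to the path before and after it enters $I$, shows that for large $B_1=B_1(\ep,M_1)$ we also have $|a|\le B_1$ in the original units, with probability at least $1-\ep$. Suppose these events jointly have positive conditional probability given $I,\psi,\phi$. Then one realization provides a pair $(a,b)$ with
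\[
 \psi(a)+\phi(b)\ge E[G\mid I,\psi,\phi]-B,
\]
and (i) holds with this pair. So (i) holds, with $|a|\le B_1$, outside probability $2\ep$.

\emph{Condition (ii).} We have $G-U_sG\le\mL_I(a,b)-\mL_I(a+s,b+s)$. Use \eqref{rare} and the equicontinuity in (L3), taking $R$ large and then $s_0$ small. This makes the right side as small as we like in probability, uniformly in $|s|\le s_0$ and in small $N$. The left side is centered and has bounded fourth moment, so by \eqref{interp} it is small in $L^2$. By Markov's inequality we can fix $s_0$ so that (ii) holds outside probability $\ep$.

\emph{Condition (iii).} Take $K,\delta$ from Lemma \ref{additive}, and let $h=N/K$. Since $q(h)-q(Kh)\to0$, \eqref{hoef} shows that (iii) holds outside probability $\ep$ when $h$ is small.

Return to the original units. Let $a_I$ be the first rational point of $[-B_1,B_1]$, in a fixed enumeration, such that conditionally on $\psi,\phi$,
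\[
 \sum_{J\subset I}\|\xi_J-\bar S^M_J(a_I)\|^2\le2\ep N.
\]
By Lemma \ref{additive} and continuity in $a$, such a point exists outside probability $4\ep$. Otherwise put $a_I=0$; the sum is then at most $CN$ by (L4). Take $a_J=a_I$ for $J\subset I$, and use the second bound in \eqref{hoef}.
\end{proof}

\subsection{Step 5. Proof of Proposition \ref{flat}.}
Fix a limit and $\ep>0$, and take $M$ as above. We first show that there is $s_1>0$ such that, for all small $h$ and $|J|=h$,
\begin{equation}\label{homog}
 \sup_{|s|\le s_1}\big\|\bar S^M_J(0)-\bar S^M_J(s)\big\|^2\le C\ep h.
\end{equation}
Take $Z=\mL_{0,1}(0,0)$, and fix $N$ with $q(0+)-q(N)\le\ep$. Define $\xi_J$ relative to the slabs $I$ of this length $N$. By \eqref{hoef} and Lemma \ref{influence}, for small $h$,
\[
 \sum_J\|\xi_J-\bar S^M_J(a_J)\|^2\le C\ep.
\]
Applying $U_s$ to slab $J$ alone preserves the measure, so also $\sum_J\|U_s\xi_J-\bar S^M_J(a_J+s)\|^2\le C\ep$. Moreover
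\[
 \sum_J\|U_s\xi_J-\xi_J\|^2\le\sum_I\|U_sG_I-G_I\|^2.
\]
The right side does not depend on $h$. It tends to $0$ with $s$, because the shifts act continuously on $L^2$. Finally, $\|\bar S^M_J(a_J+s)-\bar S^M_J(a_J)\|$ equals the norm in \eqref{homog}, since $a_J$ is independent of $\mF_J$. There are $1/h$ slabs $J$, so \eqref{homog} follows.

Now take $B_1$ from Lemma \ref{influence} with $M_1=R$, and let $t=2^{-j}$ satisfy $B_1\Delta_t\le s_1$. For $|x|,|y|\le R$ let $Z'=\mL_{0,t}(x\Delta_t,y\Delta_t)$. Apply Lemma \ref{influence} to the limit rescaled by $t$. The resulting points satisfy $|a_J|\le s_1$ in the original units, so by \eqref{homog} they may be replaced by $0$. Thus for small $h$,
\[
 \sum_{J\subset(0,t]}\big\|\nabla_JZ'-\bar S^M_J(0)\big\|^2\le C\ep t.
\]
The Efron--Stein inequality then gives $\var\big(Z'-\sum_J\bar S^M_J(0)\big)\le C\ep t$. The sum does not depend on $(x,y)$, so
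\[
 \var\big(\mL_{0,t}(x\Delta_t,y\Delta_t)-\mL_{0,t}(0,0)\big)\le C\ep t.
\]

By Lemma \ref{tight} and the comment after it, it suffices to prove the proposition, with $\delta/2$ in place of $\delta$, for $(x,y)$ in a finite set that depends only on $R$ and $\delta$. Take $\ep$ small relative to the size of this set and to $\delta$. Then let $m=tn$, with $n$ large along the subsequence that defines the limit. \qed

\section{Proof of Theorem \ref{clt}}

We turn to (5) of Remark \ref{strategy}. Divide $X$ into the blocks $X^i=(X_{(i-1)m+1},\dots,X_{im})$.

\begin{proposition}\label{local}
For every $\ep>0$ there are an integer $m$ and a centered function $\phi$ on $\mA^m$ with the following property. Let $\Sigma^X(u,v)$ be the sum of $\phi(X^i)$ over the blocks contained in $(u_1,v_1]$. For every $M$ and all sufficiently large $n$,
\[
 E\var\big(L(u,v)-\Sigma^X(u,v)\ \big|\ Y\big)\le C\ep n
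\]
whenever $v-u=(n,\rho n+s)$ with $|s|\le M\Delta_n$.
\end{proposition}

We choose $B$ large, then $R$ large, then $\delta$ small, all depending only on $\ep$ and the model. We then take a large flat scale $m$ from Proposition \ref{flat}, applied with $R+1$ and $\delta$. It stays fixed as $n\to\infty$. Moving $u,v$ by $O(m)$ and translating, we may assume $u_1=0$ and $n=km$. Write $Z=L(u,v)$, and take $z_i,\hz_i$ from Lemma \ref{select}, which applies for large $n$.

The variable $\xi$ of Proposition \ref{flat} is a function $\xi(x,y)$ of $m$ letters of $X$ and $\lfloor\rho m\rfloor$ letters of $Y$. Truncate it at $\pm B$ to get $\bar\xi$. By \eqref{bd}, $P(\bar\xi\ne\xi)\le Ce^{-cB^2}$. Decompose
\[
 \bar\xi(x,y)=\xi_1(x)+\xi_2(y)+\chi(x,y),
\]
where $\xi_1$ is centered and $\chi$ has mean zero in each argument separately. Then $\var(\xi_1)\le C$ and $|\chi|\le4B$. We take $\phi=\sqrt m\,\xi_1$.

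Let $Y^{i,z}$ be the $\lfloor\rho m\rfloor$ letters that follow position $\lfloor\rho(i-1)m+z\rfloor$. Let $\chi_i=\chi(X^i,Y^{i,\hz_i})$ if step $i$ is regular, and $\chi_i=0$ otherwise.

\subsection{Step 1. The influence of a block.}
Let $\nabla_iZ$ be $Z$ minus its average over $X^i$. We claim that
\begin{equation}\label{lin}
 \frac1k\sum_i\big\|m^{-1/2}\nabla_iZ-\xi_1(X^i)-\chi_i\big\|^2\le\ep.
\end{equation}
Let $Z^{(i)}$ be the score obtained when $X^i$ is replaced by an independent copy $\tilde X^i$, and put
\[
 \Theta_i=\frac{Z-Z^{(i)}}{\sqrt m}-1_{\{i\text{ regular}\}}\big[\bar\xi(X^i,Y^{i,\hz_i})-\bar\xi(\tilde X^i,Y^{i,\hz_i})\big].
\]
By \eqref{bd}, $E\Theta_i^4\le CB^4$.

We can bound $Z^{(i)}$ from below by keeping all the offsets $z_j$. So $Z-Z^{(i)}$ is at most the decrease in $T_{(i-1)m,im}(z_{i-1},z_i)$ caused by the replacement. Suppose step $i$ is regular, and that for both $X^i$ and $\tilde X^i$ the flatness in Proposition \ref{flat} holds around $\hz_i$ and the truncation has no effect. Then $\Theta_i\le2\delta$. Hence by \eqref{rare},
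\[
 \frac1k\sum_iP(\Theta_i>2\delta)\le\pi_0:=C\big(\delta+e^{-cB^2}+\eta(R)\big).
\]

On the other hand $E(Z-Z^{(i)})=0$, and the bracket in $\Theta_i$ is centered for each fixed value of $\hz$. So \eqref{ent} gives $\sum_iE\Theta_i\ge-CBk\,\eta(R)$. By \eqref{interp}, the average of $E\Theta_i^2$ is therefore at most
\[
 CB^{4/3}\big(\delta+B\sqrt{\pi_0}+B\eta(R)\big)^{2/3}.
\]
This is as small as we like, by the order in which $B,R,\delta$ were chosen. Now average $\Theta_i$ over $\tilde X^i$. The terms $\xi_1(X^i)$ of the steps that are not regular contribute at most $CB^2/R$ to the left side of \eqref{lin}. This proves the claim.

\subsection{Step 2. Averaging out the interaction.}
It remains to show that the terms $\chi_i$ contribute little variance. For $1\le j\le n^{1/3}$, let $Z^j$ be the score with both endpoints shifted by $je$, and let $\chi_i^j$ be the corresponding terms. Choose the optimal offsets in a translation covariant way. Let $\bar Z$ and $\bar\chi_i$ be the averages over $j$. Since $|\bar Z-Z|\le2n^{1/3}$, it is enough to consider $F=\bar Z-\Sigma^X(u,v)$. By \eqref{lin} and convexity,
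\begin{equation}\label{lin2}
 \sum_i\|\nabla_iF-\sqrt m\,\bar\chi_i\|^2\le\ep n.
\end{equation}

Regard the blocks $X^i$ and the single letters of $Y$ as the coordinates of the configuration $\omega$. Let $F=\sum_\tau F_\tau$ be the Hoeffding decomposition over sets $\tau$ of coordinates. By \eqref{bd}, $\sum_\tau|\tau|\,\|F_\tau\|^2\le Cn$. Obtain $\omega'$ from $\omega$ by resampling each coordinate independently with probability $\ep\le1/2$. For any function $G$,
\[
 E[G(\omega)G(\omega')]=\sum_\tau(1-\ep)^{|\tau|}\|G_\tau\|^2,
\]
so the left side is the square of a seminorm dominated by $\|G\|$.

Now $E\var(F\mid Y)$ is the sum of $\|F_\tau\|^2$ over the sets $\tau$ that contain a block of $X$. Treating $|\tau|>1/\ep$ and $|\tau|\le1/\ep$ separately, and using \eqref{lin2}, we get
\begin{equation}\label{rep}
 E\var(F\mid Y)\le C\ep n+4\sum_iE[\nabla_iF(\omega)\nabla_iF(\omega')]
 \le C\ep n+8m\sum_iE[\bar\chi_i(\omega)\bar\chi_i(\omega')].
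\end{equation}

Fix $j,j'$, and consider $\sum_i\chi_i^j(\omega)\chi_i^{j'}(\omega')$. Call $i$ \emph{separated} if the two blocks of $Y$ in the $i$th term occupy disjoint positions. The pair of rounded paths has entropy at most $2k\eta(R)^2$. Fix a value of this pair. Each separated term is then centered, because given $X$ in both configurations its factors are independent and have mean zero. Each term is bounded by $16B^2$ and shares letters with boundedly many others. As in \eqref{ent}, the separated terms thus have total expectation at most $CB^2k\,\eta(R)\le\ep k$.

If $i$ is not separated and its term is nonzero, the two paths cross row $im$ within distance $2\rho m$ of each other. Divide that row into intervals of length $m$. Let $\nu_l(\omega)$ be the fraction of the shifts $j$ whose path crosses in the $l$th interval. Then $0\le\nu_l\le1$ and $\sum_l\nu_l=1$. By translation invariance, $E\nu_l\le Cmn^{-1/3}$.

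We use the hypercontractive inequality for finite product spaces \cite[Chapter 10]{OD14}. It provides $r\in(1,2)$, depending only on $\ep$ and on the smallest positive probability of a value of a coordinate, such that
\[
 E[G(\omega)G'(\omega')]\le\|G\|_{L^r}\|G'\|_{L^r}\quad\text{for all }G,G'.
\]
In particular $r$ does not depend on $n$. Averaged over $j$ and $j'$, the probability of such a close crossing is therefore at most
\[
 \sum_{|l-l'|\le C}E[\nu_l(\omega)\nu_{l'}(\omega')]\le C\sum_l(E\nu_l)^{2/r}\le C\big(mn^{-1/3}\big)^{2/r-1}.
\]
This tends to $0$ as $n\to\infty$, uniformly in $i$. So the right side of \eqref{rep} is at most $C\ep n$ for large $n$, which proves Proposition \ref{local}. \qed

\subsection{Step 3. Conclusion.}
If the two words are interchanged, A2 holds at $1/\rho$. So Proposition \ref{local} also provides a block sum $\Sigma^Y(u,v)$, possibly with a different block length. Every square integrable $F$ satisfies $\var F\le E\var(F\mid X)+E\var(F\mid Y)$. Hence for every $M$ and all large $n$,
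\begin{equation}\label{split}
 \var\big(L(u,v)-\Sigma^X(u,v)-\Sigma^Y(u,v)\big)\le C\ep n
\end{equation}
whenever $v-u=(n,\rho n+s)$ with $|s|\le M\Delta_n$.

Take $u=0$ and $v=v_n$. Then $\Sigma^X$ and $\Sigma^Y$ are independent sums of bounded i.i.d.\ variables. So $(\Sigma^X+\Sigma^Y)/\sqrt n$ converges in law to some $N(0,\sigma_\ep^2)$, and its variance converges to $\sigma_\ep^2$. By \eqref{split},
\[
 \limsup_n\big|(\var L(0,v_n)/n)^{1/2}-\sigma_\ep\big|\le C\sqrt\ep.
\]
Letting $\ep\to0$ shows that $\sigma^2$ exists and that $(L(0,v_n)-\ell(v_n))/\sqrt n\Rightarrow N(0,\sigma^2)$.

It remains to prove $D(v_n)=o(\sqrt n)$. Changing the offsets of $u$ and $v$ by $O(\Delta_n)$ leaves $\Sigma^X$ unchanged, and changes $\Sigma^Y$ by a variable of variance $O(\Delta_n)=o(n)$. So \eqref{split} gives $\var(\hT_n(x,y)-\hT_n(0,0))\to0$ for all $x,y$. By Lemma \ref{tight}, for each $M$,
\begin{equation}\label{allflat}
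 \sup_{|x|,|y|\le M}\big|\hT_n(x,y)-E\hT_n(x,y)-\hT_n(0,0)+E\hT_n(0,0)\big|\to0\quad\text{in probability}.
\end{equation}

Consider the gain from optimizing the midpoint,
\[
 \Gamma_n=\max_z\big[T_{0,n}(0,z)+T_{n,2n}(z,0)\big]-T_{0,n}(0,0)-T_{n,2n}(0,0)\ge0.
\]
By Lemma \ref{upper}, the maximizer divided by $\Delta_n$ is tight. Apply \eqref{allflat} in both slabs. Uniformly in $|z|\le M\Delta_n$, the gain from using $z$ differs from its mean by $o(\sqrt n)$ in probability. That mean is at most a constant, by \eqref{concave}. Thus $\Gamma_n/\sqrt n\to0$ in probability.

By \eqref{bd} and Theorem \ref{rate}, $\Gamma_n/\sqrt n$ is bounded in $L^2$. Therefore
\[
 2D(v_n)-D(v_{2n})=E\Gamma_n+O(1)=o(\sqrt n).
\]
The number $d^*=\limsup_nD(v_n)/\sqrt n$ is finite by Theorem \ref{rate}, and we have shown that $2d^*\le\sqrt2\,d^*$. So $d^*=0$, which completes the proof of Theorem \ref{clt}. \qed

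\begin{thebibliography}{99}

\bibitem{AW90} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} \textbf{130} (1990), 489--528.

\bibitem{Al94} K. S. Alexander, The rate of convergence of the mean length of the longest common subsequence, \emph{Ann. Appl. Probab.} \textbf{4} (1994), 1074--1082.

\bibitem{Al97} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} \textbf{25} (1997), 30--55.

\bibitem{Al20} K. S. Alexander, Uniform fluctuation and wandering bounds in first passage percolation, arXiv:2011.07223.

\bibitem{AB26} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.

\bibitem{BSS14} R. Basu, V. Sidoravicius and A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem, arXiv:1408.3464.

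\bibitem{BSS23} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143.

\bibitem{BSS26} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.

\bibitem{BKS03} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} \textbf{31} (2003), 1970--1978.

\bibitem{BC22} B. Bukh and C. Cox, Periodic words, common subsequences and frogs, \emph{Ann. Appl. Probab.} \textbf{32} (2022), 1295--1332.

\bibitem{Ch14} S. Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.

\bibitem{CS75} V. Chv\'atal and D. Sankoff, Longest common subsequences of two random sequences, \emph{J. Appl. Probab.} \textbf{12} (1975), 306--315.

\bibitem{HI23} C. Houdr\'e and \"U. I\c{s}lak, A central limit theorem for the length of the longest common subsequences in random words, \emph{Electron. J. Probab.} \textbf{28} (2023).

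\bibitem{LM09} J. Lember and H. Matzinger, Standard deviation of the longest common subsequence, \emph{Ann. Probab.} \textbf{37} (2009), 1192--1235.

\bibitem{LMT12} J. Lember, H. Matzinger and F. Torres, The rate of the convergence of the mean score in random sequence comparison, \emph{Ann. Appl. Probab.} \textbf{22} (2012), 1046--1058.

\bibitem{Mc89} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics, 1989}, Cambridge Univ. Press, 148--188.

\bibitem{OD14} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge Univ. Press, 2014.

\bibitem{Rh95} W. T. Rhee, On rates of convergence for common subsequences and first passage time, \emph{Ann. Appl. Probab.} \textbf{5} (1995), 44--48.

\bibitem{St86} J. M. Steele, An Efron--Stein inequality for nonsymmetric statistics, \emph{Ann. Statist.} \textbf{14} (1986), 753--758.

\end{thebibliography}

\end{document}
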